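\documentclass[10pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Prob}{\mathbb P}
\newcommand{\logm}{\log^-}
\newcommand{\logp}{\log^+}
\newcommand{\weak}{\Rightarrow}
\newcommand{\Lap}{\widetilde{\Delta}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}
\newcommand{\dist}{\operatorname{dist}}

\title[The Evolution Equation for Zeros of Repeated Derivatives]{The Evolution Equation for Zeros of Repeated Derivatives of Arbitrary Complex Polynomials}
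\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P_n$ be arbitrary complex polynomials of degree $n$ whose empirical zero measures converge. We prove that every limit $(\mu_t)$ of the zero measures of $P_n^{(\lfloor tn\rfloor)}$ satisfies the conjectured equation $\partial_t\mu_t=\frac1{2\pi}\Delta\log|m_t|$ in the whole plane, up to a singular term. Here $m_t$ is the Cauchy transform of $\mu_t$. The singular term lives on open sets where $m_t$ vanishes identically, and at a null set of times. The measures in time that it can dominate are exactly those carried by countably many Beurling--Carleson sets. For bounded roots, subexponentially small noise removes it.
\end{abstract}
\maketitle

\section{Introduction}
For $n$ in an infinite set of positive integers, let $P_n$ be a complex polynomial of degree $n$. Counting zeros with multiplicity, put
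\[\mu_{n,k}:=\frac1n\sum_{z:\,P_n^{(k)}(z)=0}\delta_z,\qquad 0\le k\le n.\]
Our only standing assumption is that $\mu_{n,0}\weak\mu$ for some Borel probability measure $\mu$ on $\C$.

A \emph{limit flow} of $(P_n)$ is a weakly left-continuous family $(\mu_t)_{0\le t<1}$ of finite measures, with $\mu_0=\mu$, such that along one subsequence $\mu_{n,\lfloor tn\rfloor}\weak\mu_t$ for all but countably many $t$. We write
\[m_t(z):=\int_\C\frac{d\mu_t(w)}{z-w},\qquad \Lap:=\frac1{2\pi}\Delta.\]
Heuristic arguments predict that
\begin{equation}\label{eq:pde}
\partial_t\mu_t=\Lap\log|m_t|.
\end{equation}
This cannot always be true: the zeros of $z^n-1$ jump from the unit circle to the origin after one differentiation. In that example $m_0$ vanishes on the unit disk. We call an open disk on which $m_t=0$ almost everywhere a \emph{plateau} of $\mu_t$, and set
\[\Pi:=\{(t,z):z\text{ lies in a plateau of }\mu_t\},\qquad S:=\{t:\mu_t\text{ has a plateau}\}.\]
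A nonempty compact set $E\subset[0,1]$ is a \emph{Beurling--Carleson set} \cite{Car52} if
\[\int_0^1\log\frac1{\dist(t,E)}\,dt<\infty.\]
Such a set has Lebesgue measure zero.

We show that plateaus are the only obstruction to \eqref{eq:pde}, and that they are rare.

\begin{theorem}\label{thm:main}
Every subsequence of $(P_n)$ has a limit flow. Every limit flow has the following properties.
\begin{enumerate}
\item $\mu_t(\C)=1-t$, and $(t,z)\mapsto\log|m_t(z)|$ is locally integrable on $[0,1)\times\C$.
\item The set $S$ is contained in a countable union of Beurling--Carleson sets.
\item There is a unique positive Radon measure $\sigma$ on $[0,1)\times\C$, carried by $\Pi$, such that
\begin{equation}\label{eq:main}
\int f\,d\mu_t-\int f\,d\mu=\int_0^t\!\!\int_\C\Lap f\,\log|m_s|\,d^2z\,ds-\int_{[0,t)\times\C}\Lap f(z)\,d\sigma(s,z)
\end{equation}
for every $t\in[0,1)$ and $f\in C_c^\infty(\C)$.
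\item Let $f\in C_c^\infty(\C)$ and $k=\lfloor tn\rfloor$. Along the subsequence defining the flow,
\[\sum_{z:\,P_n^{(k+1)}(z)=0}f(z)-\sum_{z:\,P_n^{(k)}(z)=0}f(z)\longrightarrow\int_\C\Lap f\,\log|m_t|\,d^2z\]
in Lebesgue measure, as functions of $t\in[0,1)$.
\end{enumerate}
\end{theorem}

We call $\sigma$ the \emph{collapse measure} of the flow. For $z^n-1$ it is $\delta_0\otimes\logm|z|\,d^2z$. By (3), equation \eqref{eq:pde} holds in distributions on every open set that misses $\Pi$, whatever the regularity of $\mu_t$ there. The sums in (4) are not divided by $n$. Thus, for all but $o(n)$ orders, the macroscopic zero distribution determines the effect of a single differentiation on a smooth statistic up to an error $o(1)$.

The restriction on the times of collapse is optimal.

\begin{theorem}\label{thm:sharp}
For a finite Borel measure $\tau$ on $[0,1)$, the following are equivalent.
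\begin{enumerate}
\item $\tau$ is carried by a countable union of Beurling--Carleson sets.
\item Some sequence of polynomials has a limit flow such that $\sigma(A\times\C)>0$ for every Borel set $A$ with $\tau(A)>0$.
\end{enumerate}
\end{theorem}

In particular, collapse need not consist of jumps. It can be spread over a Cantor set of times. It is, however, destroyed by a very small amount of randomness.

\begin{theorem}\label{thm:random}
Suppose that the zeros $X_{n,1},\ldots,X_{n,n}$ of $P_n$ are random and lie in a fixed disk, that $\mu_{n,0}\weak\mu$ almost surely, and that for every $\varepsilon>0$,
\begin{equation}\label{eq:noise}
\sum_n\sum_{j=1}^n\E\sup_{w\in\C}\Prob\bigl(|X_{n,j}-w|<e^{-\varepsilon n}\,\big|\,X_{n,i},\ i\ne j\bigr)<\infty.
\end{equation}
Then, almost surely, every limit flow has $\sigma=0$. It is therefore a weakly continuous solution of \eqref{eq:pde} on $(0,1)\times\C$ with initial value $\mu$.
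\end{theorem}

Condition \eqref{eq:noise} holds for arbitrary deterministic points perturbed independently and uniformly in disks of radius $e^{-o(n)}$. It holds for i.i.d.\ roots with $\mu(B(w,r))\le Cr^\alpha$ for some $\alpha>0$. It also holds for the randomly labelled eigenvalues of a Haar unitary matrix, since each angle has conditional density at most $n$.

Pemantle and Rivin~\cite{PR13} asked whether one differentiation preserves the limiting distribution of i.i.d.\ roots, and Kabluchko~\cite{Kab15} proved that it does. After work on higher derivatives in \cite{BLR22,MV24,ANP26}, Zhu~\cite{Zhu26} obtained almost sure convergence for every law and all orders $k_n=o(n)$. That paper is our starting point. For one derivative of deterministic polynomials with compactly supported $\mu$, Totik~\cite{Tot19} showed that the distribution is preserved when the support has connected complement, and that counterexamples are unstable. All of these results concern the time $t=0$.

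For positive times, Steinerberger~\cite{Ste19} proposed an equation for real roots and asked for its analogue in the complex plane. The real case is understood through free convolution \cite{HK23}. O'Rourke and Steinerberger~\cite{OS21} proposed an equation for rotationally invariant distributions. The radial prediction has been confirmed for independent coefficients \cite{FY19,HK23,HHJK}, for roots equally spaced on concentric circles \cite{NV26,HP26}, and, by O'Rourke~\cite{OR26} and Jalowy~\cite{Jal26}, for i.i.d.\ roots under logarithmic moment assumptions. Jalowy also treats some non-radial i.i.d.\ laws through a self-consistent equation. Powers of a fixed polynomial are studied in \cite{BHS24}.

Hall, Ho, Jalowy, and Kabluchko \cite[Section~1.2 and Appendix~A]{HHJK} derived \eqref{eq:pde} heuristically for general deterministic sequences, in the form of an equation for the logarithmic potential. Mart\'inez-Finkelshtein and Rakhmanov~\cite{MR24} proved its holomorphic form, the Hopf equation, in a domain outside the support. To our knowledge, on the support it was previously known only for real roots and for particular models such as those above. For the holomorphic heat flow, whose nonlinearity is quadratic instead of logarithmic, see the recent preprint \cite{Heat26}.

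Unlike the results for particular models, Theorem~\ref{thm:main} does not assert that the limit flow is unique. In this generality it is not, as one sees by alternating $z^n-1$ with polynomials whose roots are i.i.d.\ uniform on the circle.

The theorem does give the law of motion expected in \cite{HK23,HHJK}, wherever the velocity is continuous. We identify complex numbers with planar vectors.

\begin{corollary}\label{cor:transport}
Suppose that, on an open set $O\subset(0,1)\times\C$, the Cauchy transform of a limit flow agrees almost everywhere with a continuous nowhere vanishing function $m$. Put $V:=-1/m$. Then
\[\partial_t\mu_t+\operatorname{div}(\mu_tV)=0\qquad\text{on }O.\]
If moreover $m\in C^1(O)$, then $\partial_tV+(V\cdot\nabla)V=0$, so the zero distribution is transported along straight lines.
\end{corollary}

\subsection{Outline of the proof and organization}
Put $v_{n,k}:=\frac1n\log|n^{-k}P_n^{(k)}|$, and let $m_{n,k}$ be the Cauchy transform of $\mu_{n,k}$. Then
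\begin{equation}\label{eq:discrete}
v_{n,k+1}-v_{n,k}=\frac1n\log|m_{n,k}|.
\end{equation}
The Cauchy transforms converge strongly, so the whole difficulty in passing to the limit lies in their small values. For random roots these are usually controlled by anti-concentration. We instead record their contribution in a positive measure $\sigma$, obtain
\[\partial_tu=\log|m|-\sigma\]
for the limiting potential $u$, and then locate $\sigma$.

The main tool is Taylor's formula. It shows that if $u$ decreases in time at rate $\Lambda$ at a point, then its spatial slope there is at most $e^{-\Lambda}$. At points of differentiability this is exactly the missing inequality, so $\sigma$ is singular. At a typical point of $\sigma$ the rate is infinite. Either the decrease is fast enough to make $u$ locally constant in space, which gives a plateau, or there are arbitrarily small scales on which $|m|$ is exponentially small on average. In the second case a maximal function of $\logm|m|$ is as large as $\sigma$ on short time intervals. This is impossible, because that maximal function is integrable and $\sigma$ is singular.

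The use of compactness of potentials, of a one-sided bound in \eqref{eq:discrete}, and of Cauchy's estimate across a linear number of orders follows \cite{Zhu26}. The maximal function is the logarithm of the minimal operator of Cruz-Uribe and Neugebauer~\cite{CN95}, and we estimate it as one does median maximal functions \cite{Str79}. The proof of Theorem~\ref{thm:random} leaves out one root at a time, a device that is also central in \cite{Jal26}.

Section~\ref{sec:prelim} constructs $u$ and $\sigma$. Section~\ref{sec:ac} shows that $\sigma$ is singular. Section~\ref{sec:singular} shows that it is carried by plateaus and estimates the set of plateau times. Section~\ref{sec:proofs} proves the results stated above.

\section{Subharmonic and polynomial preliminaries}\label{sec:prelim}
We write $\log^\pm x:=\max\{0,\pm\log x\}$, and $|A|$ for the area of $A\subset\C$. The Wirtinger derivatives are $\partial$ and $\bar\partial$. Subharmonic functions are upper semicontinuous and not identically $-\infty$. The Riesz measure of such a function $w$ is $\Lap w$.

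\subsection{Subharmonic functions and Cauchy transforms}
The following facts are standard; see \cite[Section~3.2]{Hor94} and \cite[Chapter~2]{Ran95}.

\begin{lemma}\label{lem:facts}
Let $w_j$ and $w$ be subharmonic on $\C$.
\begin{enumerate}
\item If $(w_j)$ is locally uniformly bounded above and does not tend to $-\infty$ locally uniformly, then a subsequence converges in $\Lloc$ to a subharmonic function.
\item If $w_j\to w$ in $\Lloc$ and $z_j\to z$, then $\limsup_jw_j(z_j)\le w(z)$.
\item The mean of $w$ over $B(z,r)$ decreases to $w(z)$ as $r\downarrow0$. Hence an inequality between subharmonic functions that holds almost everywhere holds everywhere. If $w\le w(z)$ on $B(z,r)$, then $w$ is constant there.
\end{enumerate}
\end{lemma}

The Cauchy transforms of positive measures of mass at most one are bounded in $L^1(K)$ for each compact $K$. If such measures converge vaguely, their Cauchy transforms converge in $\Lloc$. Both assertions follow by replacing $1/z$ with $\bar z/\max\{|z|,\varepsilon\}^2$. This kernel is continuous, vanishes at infinity, and differs from $1/z$ by $O(\varepsilon)$ in $L^1(\C)$.

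\begin{lemma}\label{lem:gradient}
There is an absolute constant $C$ with the following property. If $w$ is subharmonic on $\C$, $w(z)>-\infty$, and $w\le w(z)+\omega$ on $B(z,2r)$, then
\[\frac1{\pi r^2}\int_{B(z,r)}|\nabla w|\le\frac{C\omega}r.\]
\end{lemma}
\begin{proof}
By scaling, take $z=0$ and $r=1$. The function $g:=w-w(0)-\omega$ is nonpositive on $B(0,2)$ and has mean at least $-\omega$ there. Thus $\|g\|_{L^1(B(0,2))}\le4\pi\omega$. Testing $\Delta g$ against a cutoff function shows that the Riesz mass of $B(0,3/2)$ is $O(\omega)$. The logarithmic potential $p$ of this part of the Riesz measure has norm $O(\omega)$ in $W^{1,1}(B(0,2))$. The function $g-p$ is harmonic on $B(0,3/2)$ with $L^1$ norm $O(\omega)$, so its gradient is $O(\omega)$ on $B(0,1)$.
\end{proof}

\subsection{Conservation of mass}
Multiply $P_n$ by a constant so that $\max_{|z|\le1}|P_n(z)|=1$. With $v_{n,k}$ as in the introduction,
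\[\Lap v_{n,k}=\mu_{n,k},\qquad 2\partial v_{n,k}=m_{n,k}=\frac{P_n^{(k+1)}}{nP_n^{(k)}}.\]
Bernstein's inequality gives $|P_n^{(k)}|\le n^k$ on the unit disk. By the maximum principle outside that disk,
\begin{equation}\label{eq:upper}
v_{n,k}(z)\le\Bigl(1-\frac kn\Bigr)\logp|z|.
\end{equation}

\begin{lemma}\label{lem:mass}
Suppose that $k_n/n\to t\in[0,1)$ along a subsequence. Then $(v_{n,k_n})$ is relatively compact in $\Lloc$, and each of its limit points has total Riesz mass $1-t$.
\end{lemma}
\begin{proof}
Fix $0<\varepsilon<(1-t)/2$. Choose $R\ge1$ such that $P_n$ has at least $(1-\varepsilon)n$ zeros in $B(0,R)$ for large $n$, and let $r^\varepsilon\ge8R$. For such a zero $x$, the Blaschke factor $r(z-x)/(r^2-\bar xz)$ has modulus at most $4R/r$ on the unit disk. Dividing $P_n$ by these factors and using the maximum principle gives
\[\max_{|z|=r}|P_n(z)|\ge\Bigl(\frac r{4R}\Bigr)^{(1-\varepsilon)n}.\]
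Write $P_n=\sum_jc_jz^j$. Since $n+1\le2^n$, some $j$ satisfies $|c_j|r^j\ge r^{(1-\varepsilon)n}(8R)^{-n}$. As $|c_j|\le1$, this forces $j\ge(1-2\varepsilon)n\ge k_n$ for large $n$. The coefficient of $z^{j-k_n}$ in $P_n^{(k_n)}$ has modulus at least $k_n!\,|c_j|$, and $k!/n^k\ge e^{-n}$. Cauchy's inequality therefore gives
\[\max_{|z|=r}v_{n,k_n}(z)\ge\Bigl(1-\varepsilon-\frac{k_n}n\Bigr)\log r-\log(8eR).\]
Relative compactness now follows from \eqref{eq:upper} and Lemma~\ref{lem:facts}(1).

Let $w$ be a limit point. By Lemma~\ref{lem:facts}(2), the nonnegative superharmonic function $(1-t)\log(2r)-w$ on $\overline{B(0,2r)}$ is at most $\varepsilon\log r+O(1)$ at some point of modulus $r$. The Poisson kernel at that point is at least $1/3$. Hence the mean of $w$ on $|z|=2r$ lies between $(1-t-3\varepsilon)\log r-O(1)$ and $(1-t)\log(2r)$. By Jensen's formula, this mean divided by $\log r$ tends to the total Riesz mass as $r\to\infty$. Let $\varepsilon\to0$.
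\end{proof}

\subsection{The limiting potential}
We will need values of the limit at individual points. Given a subsequence, define
\begin{equation}\label{eq:u}
u_t(z):=\limsup_{n\to\infty,\ k/n\to t,\ \zeta\to z}v_{n,k}(\zeta),\qquad 0\le t\le1.
\end{equation}
This function is upper semicontinuous in $(t,z)$, and $u_t(z)\le\logp|z|$.

\begin{lemma}\label{lem:limit}
Every subsequence has a further subsequence along which the following hold.
\begin{enumerate}
\item For $t<1$, the function $u_t$ is subharmonic with Riesz mass $1-t$. Also $v_{n,0}\to u_0$ in $\Lloc$.
\item The map $t\mapsto u_t$ from $[0,1)$ to $\Lloc$ is left-continuous and has at most countably many discontinuities.
\item If this map is continuous at $t$ and $k_n/n\to t$, then $v_{n,k_n}\to u_t$ in $\Lloc$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:mass}, choose the subsequence so that $v_{n,\lfloor qn\rfloor}\to w_q$ for every rational $q\in[0,1)$. Let $\varphi\in C_c(\C)$ be nonnegative. From \eqref{eq:discrete} and $\log x\le x$,
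\begin{equation}\label{eq:monotone}
\int\varphi\,(v_{n,l}-v_{n,k})\le C_\varphi\frac{l-k}n,\qquad k\le l.
\end{equation}
Hence $q\mapsto\int\varphi w_q-C_\varphi q$ is nonincreasing.

If $q_i\to t<1$, we can approximate $w_{q_i}$ increasingly well by functions $v_{n_i,k_i}$ with $k_i/n_i\to t$. By Lemma~\ref{lem:mass}, the sequence $(w_{q_i})$ is relatively compact, and its limit points have Riesz mass $1-t$. Together with monotonicity, this shows that the one-sided limits $w_{t-}$ and $w_{t+}$ exist in $\Lloc$. We put $w_{0-}:=w_0$. The map $t\mapsto w_{t-}$ is left-continuous with right limits $w_{t+}$. Testing against countably many $\varphi$ shows that $w_{t-}=w_{t+}$ outside a countable set. By \eqref{eq:monotone}, every limit point $w$ of a sequence $v_{n,k_n}$ with $k_n/n\to t$ satisfies
\[w_{t+}\le w\le w_{t-}.\]

It remains to show that $u_t=w_{t-}$ everywhere. The last inequality and Lemma~\ref{lem:facts}(2) give $u_t\le w_{t-}$. Conversely, $u_q\ge w_q$ almost everywhere for rational $q$. For $t>0$, let $q\uparrow t$ along a sequence on which $w_q\to w_{t-}$ almost everywhere. Upper semicontinuity of $u$ gives $u_t\ge w_{t-}$ almost everywhere, and this also holds at $t=0$. The mean value inequality now yields $w_{t-}(z)\le\sup_{B(z,r)}u_t$ for all $z$ and $r$. Letting $r\to0$ gives $w_{t-}(z)\le u_t(z)$.
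\end{proof}

Until the end of Section~\ref{sec:singular}, we fix such a subsequence and put $\mu_t:=\Lap u_t$. Since the masses converge, the vague convergence supplied by Lemma~\ref{lem:limit} is weak, and $(\mu_t)$ is a limit flow. Passing to the limit in $2\partial v_{n,k}=m_{n,k}$ and using left continuity, we obtain, for every $t<1$,
\[2\partial u_t=m_t,\qquad|\nabla u_t|=|m_t|\qquad\text{almost everywhere}.\]
We set $m_t(z)=0$ where its defining integral does not converge absolutely. Then $m_t(z)$ is Borel in $(t,z)$.

\begin{lemma}[Taylor and Cauchy inequalities]\label{lem:TC}
Let $t<1$ and $z\in\C$. For $h\ne0$,
\begin{equation}\label{eq:taylor}
u_t(z+h)\le\sup_{0\le s\le1-t}\Bigl\{u_{t+s}(z)+s\log\frac{e|h|}s\Bigr\},
\end{equation}
where the last term is zero at $s=0$. For $0<s\le1-t$ and $r>0$,
\begin{equation}\label{eq:cauchy}
u_{t+s}(z)\le\max_{|\zeta-z|\le r}u_t(\zeta)+s\log\frac sr.
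\end{equation}
\end{lemma}
\begin{proof}
Taylor's formula and $j!\ge(j/e)^j$ give
\[v_{n,k}(\zeta+h)\le\frac{\log(n+1)}n+\max_{0\le j\le n-k}\Bigl\{v_{n,k+j}(\zeta)+\frac jn\log\frac{e|h|}{j/n}\Bigr\}.\]
Apply this along a sequence realizing $u_t(z+h)$ in \eqref{eq:u}, and pass to a subsequence on which the maximizing ratio $j/n$ converges. This proves \eqref{eq:taylor}. Cauchy's estimate and $j!\le j^j$ give
\[v_{n,k+j}(\zeta)\le\max_{|\xi-\zeta|\le r}v_{n,k}(\xi)+\frac jn\log\frac{j/n}r.\]
Apply this with $k=\lfloor tn\rfloor$ along a sequence realizing $u_{t+s}(z)$, and pass to a subsequence on which the maximizing point converges. This proves \eqref{eq:cauchy}.
\end{proof}

\subsection{The collapse measure}
Put $\ell_n(t,z):=\log|m_{n,\lfloor tn\rfloor}(z)|$ and $\ell(t,z):=\log|m_t(z)|$. Summing \eqref{eq:discrete} gives
\begin{equation}\label{eq:sum}
v_{n,k}(z)-v_{n,0}(z)=\int_0^{k/n}\ell_n(t,z)\,dt\qquad\text{for almost every }z.
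\end{equation}

\begin{lemma}\label{lem:defect}
We have $\ell\in\Lloc([0,1)\times\C)$. Along a further subsequence, $|\ell_n-\ell|\,dt\,d^2z$ converges vaguely to a positive Radon measure $\sigma$ on $[0,1)\times\C$. For all $t<1$ and $\varphi\in C_c(\C)$,
\begin{equation}\label{eq:potential}
\int\varphi\,(u_t-u_0)\,d^2z=\int_0^t\!\!\int\varphi\,\ell\,d^2z\,ds-\int_{[0,t)\times\C}\varphi\,d\sigma.
\end{equation}
\end{lemma}
\begin{proof}
Let $K$ be compact and $T<1$. For almost every $t$, we have $m_{n,\lfloor tn\rfloor}\to m_t$ in $L^1(K)$, with uniformly bounded norms. The convergence therefore holds in $L^1([0,1)\times K)$. The map $x\mapsto\max\{\log|x|,-\Lambda\}$ is Lipschitz on $\C$, so
\begin{equation}\label{eq:truncate}
\max\{\ell_n,-\Lambda\}\to\max\{\ell,-\Lambda\}\quad\text{in }L^1([0,1)\times K)\qquad(\Lambda\ge0).
\end{equation}
In particular, the positive parts of $\ell_n$ are bounded in this space. By \eqref{eq:sum} with $k=\lceil Tn\rceil$ and Lemma~\ref{lem:mass}, the negative parts are bounded in $L^1([0,T]\times K)$. Fatou's lemma shows that $\ell$ is locally integrable, and vague compactness supplies $\sigma$.

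Letting $\Lambda\to\infty$ in \eqref{eq:truncate} shows that $(\ell_n-\ell)^+\to0$ in $\Lloc$. Thus $(\ell-\ell_n)\,dt\,d^2z$ also converges to $\sigma$. We may pass to the limit in \eqref{eq:sum} at each continuity time $t$ of $u$ for which $\sigma(\{t\}\times\C)=0$. This proves \eqref{eq:potential} outside a countable set. Both sides are left-continuous and vanish at $t=0$, so it holds for all $t$.
\end{proof}

By \eqref{eq:potential}, the spatial marginal of $\sigma|_{[0,t)\times\C}$ is absolutely continuous for every $t<1$. We can therefore disintegrate
\[d\sigma(t,z)=d\sigma_z(t)\,d^2z.\]

\begin{lemma}\label{lem:lines}
For almost every $z$, the value $u_0(z)$ is finite, $\ell(\cdot,z)$ is locally integrable on $[0,1)$, $\sigma_z$ is locally finite, and
\begin{equation}\label{eq:line}
u_t(z)=u_0(z)+\int_0^t\ell(s,z)\,ds-\sigma_z([0,t))\qquad\text{for every }t\in[0,1).
\end{equation}
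We call such points \emph{regular}.
\end{lemma}
\begin{proof}
By Fubini's theorem and \eqref{eq:potential}, for almost every $z$ the finiteness assertions hold and \eqref{eq:line} holds at all rational times. We may also assume that $z$ is a Lebesgue point of each function
\[G_{p,q}(\zeta):=\int_p^q\logp|m_s(\zeta)|\,ds,\qquad 0\le p<q<1\text{ rational}.\]
Let $g(t)$ be the right side of \eqref{eq:line}, which is left-continuous, and let $t>0$. Upper semicontinuity gives $u_t(z)\ge\lim_{p\uparrow t}g(p)=g(t)$. For rational $p<t<q$, \eqref{eq:potential} gives $u_t\le u_p+G_{p,q}$ almost everywhere. Averaging over disks shrinking to $z$, we obtain $u_t(z)\le g(p)+G_{p,q}(z)$. Letting $p\uparrow t$ and $q\downarrow t$ gives $u_t(z)\le g(t)$.
\end{proof}

\section{The absolutely continuous part: Taylor expansion}\label{sec:ac}
Equation \eqref{eq:line} gives $\partial_tu\le\log|m|$. The Taylor inequality gives the reverse bound at almost every point.

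\begin{proposition}\label{prop:singular}
For almost every $z$, the measure $\sigma_z$ is singular with respect to Lebesgue measure.
\end{proposition}
\begin{proof}
Let $\theta(t,z)\ge0$ be a jointly measurable version of the density of the absolutely continuous part of $\sigma_z$. For almost every $(t,z)$, the point $z$ is regular and is a Lebesgue point of $m_t$, and $s\mapsto u_s(z)$ is differentiable at $t$ with finite derivative
\[a=\log|m_t(z)|-\theta(t,z).\]
Fix such a pair and a number $b>a$. There is $s_0>0$ such that $u_{t+s}(z)\le u_t(z)+bs$ for $0\le s\le s_0$. The terms of \eqref{eq:taylor} with $s\ge s_0$ tend to $-\infty$ uniformly as $h\to0$, because $u_{t+s}(z)\le\logp|z|$. Moreover,
\[\sup_{s\ge0}\Bigl\{bs+s\log\frac{e|h|}s\Bigr\}=e^b|h|.\]
Consequently,
\begin{equation}\label{eq:cone}
u_t(z+h)\le u_t(z)+e^b|h|\qquad\text{for all sufficiently small }h.
\end{equation}

Let $c_r\ge u_t(z)$ be the mean of $u_t$ over $B(z,r)$, and put $w_r(h):=(u_t(z+rh)-c_r)/r$ on the unit disk. These functions have mean zero. Since $z$ is a Lebesgue point of $m_t=2\partial u_t$, their gradients converge in $L^1$ to the gradient of $h\mapsto\operatorname{Re}(m_t(z)h)$. By the Poincar\'e inequality, $w_r$ converges to this linear function in $L^1$ as $r\to0$. By \eqref{eq:cone}, $w_r(h)\le e^b|h|$ for small $r$. Hence $|m_t(z)|\le e^b$. Letting $b\downarrow a$ gives $\theta(t,z)=0$.
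\end{proof}

\section{The singular part: plateaus}\label{sec:singular}
Proposition~\ref{prop:singular} still allows $\sigma$ to contribute at every time, on a moving set of zero area. In that case \eqref{eq:pde} could fail on every time interval without any plateau being present. We now exclude this.

\subsection{Two real-variable estimates}
Define
\[F(t,z):=\sup_{0<r\le1}\logm\Bigl(\frac1{\pi r^2}\int_{B(z,r)}|m_t|\Bigr).\]
The supremum may be restricted to rational $r$, so $F$ is Borel. The Hardy--Littlewood maximal function of $\logm|m_t|$ need not be locally integrable. Taking the logarithm after averaging removes this problem.

\begin{lemma}\label{lem:minimal}
The function $F$ is locally integrable on $[0,1)\times\C$.
\end{lemma}
\begin{proof}
Let $K$ be compact and let $K'$ be its closed $1$-neighborhood. Fix $t$. For $\lambda>0$, put
\[A_\lambda:=\{\zeta\in K':|m_t(\zeta)|<2e^{-\lambda}\}.\]
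If $z\in K$ and $F(t,z)>\lambda$, then by Markov's inequality $A_\lambda$ occupies more than half of some disk centered at $z$. The weak type $(1,1)$ inequality for the maximal function of $\mathbf 1_{A_\lambda}$ gives
\[|\{z\in K:F(t,z)>\lambda\}|\le C|A_\lambda|.\]
Integrating in $\lambda$, we obtain
\[\int_KF(t,z)\,d^2z\le C\int_{K'}\bigl(\log2+\logm|m_t|\bigr)\,d^2z.\]
The right side is locally integrable in $t$ by Lemma~\ref{lem:defect}.
\end{proof}

The next lemma is a one-sided form of the differentiation theorem for measures.

\begin{lemma}\label{lem:density}
Let $\nu$ be a locally finite singular measure on $[0,1)$, and let $G\ge1$ be locally integrable. For $\nu$-almost every $t$,
\[\frac{\nu([t,t+s))}{\int_t^{t+s}G}\to\infty\qquad\text{as }s\downarrow0.\]
\end{lemma}
\begin{proof}
Let $N$ be a Lebesgue null set carrying $\nu$, and let $A_M$ be the set of points of $N$ at which the lower limit of the ratio is less than $M$. Choose a relatively open set $O\supset N$ with $\int_OG<\varepsilon$. Each $t\in A_M$ lies in a relatively open interval $I\subset O$ with $\nu(I)<M\int_IG$: take a suitable interval $[t,t+s)$ and, if $t>0$, enlarge it slightly to the left. Countably many of these intervals cover $A_M$. Any finite family of intervals has a subfamily with the same union that covers no point more than twice. Hence the outer $\nu$-measure of $A_M$ is at most $2M\varepsilon$. Let $\varepsilon\to0$ and take the union over integers $M$.
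\end{proof}

\subsection{Collapse forces a plateau}
For an open disk $B$, let $E_B$ be the set of times at which $B$ is a plateau. Equivalently, $t\in E_B$ if $u_t$ is constant on $B$. The set $E_B$ is Borel. The set $\Pi$ is the union of the sets $E_B\times B$ over disks with rational center and radius, so it is Borel too.

\begin{proposition}\label{prop:plateau}
The measure $\sigma$ is carried by $\Pi$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:singular} and Lemma~\ref{lem:minimal}, almost every $z$ is a regular point for which $\sigma_z$ is singular and
\[G(t):=1+|\ell(t,z)|+F(t,z)\]
is locally integrable. Fix such a point, and fix a time $t$ at which the conclusion of Lemma~\ref{lem:density} holds for $\sigma_z$ and $G$. It suffices to prove that $(t,z)\in\Pi$.

For $0<s\le1-t$, put $D(s):=u_t(z)-u_{t+s}(z)$. By \eqref{eq:line}, for small $s$,
\[\bigl|D(s)-\sigma_z([t,t+s))\bigr|\le\int_t^{t+s}G=o\bigl(\sigma_z([t,t+s))\bigr).\]
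It follows that
\begin{equation}\label{eq:dominant}
\int_t^{t+s}G=o(D(s)),\qquad\frac{D(s)}s\to\infty\qquad\text{as }s\downarrow0.
\end{equation}
Since $\sigma_z([t,t+s))$ is nondecreasing in $s$, there is also $s_0\in(0,1-t)$ such that
\begin{equation}\label{eq:almost-monotone}
0\le D(s')\le2D(s)\qquad\text{for }0<s'\le s\le s_0.
\end{equation}
Define
\[\rho(s):=\frac se\exp\Bigl(\frac{D(s)}s\Bigr)\in(0,\infty].\]
This is the radius at which the Taylor term of order $s$ overtakes the constant term. Indeed,
\begin{equation}\label{eq:rho}
u_{t+s}(z)+s\log\frac{e|h|}s=u_t(z)+s\log\frac{|h|}{\rho(s)}.
\end{equation}
If $\inf_s\rho(s)>0$, then \eqref{eq:taylor} gives $u_t\le u_t(z)$ on a disk centered at $z$. By Lemma~\ref{lem:facts}(3), this disk is a plateau, as required.

Suppose instead that $\inf_s\rho(s)=0$. Since $u$ is upper semicontinuous, $\rho$ is lower semicontinuous. For large integers $i$, it therefore attains a positive minimum $\rho_i$ on $[1/i,1-t]$, at some point $s_i$. We have $\rho_i\to0$, and hence $s_i\to0$. Put $\Lambda_i:=D(s_i)/s_i$. Then
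\[\Lambda_i\to\infty,\qquad\rho_i=s_ie^{\Lambda_i-1},\qquad\rho(s)\ge\rho_i\quad\text{for }s\ge s_i.\]
Take $i$ so large that $s_i\le s_0$ and $2s_i\le\rho_i\le1$.

Let $0<|h|\le\rho_i$. By \eqref{eq:rho}, the terms of \eqref{eq:taylor} with $s\ge s_i$ are at most $u_t(z)$. For $s<s_i$ we have $D(s)\ge0$, and $s\log(e\rho_i/s)$ is increasing on $(0,\rho_i]$. These terms are therefore at most
\[u_t(z)+s_i\log\frac{e\rho_i}{s_i}=u_t(z)+D(s_i).\]
Thus $u_t\le u_t(z)+D(s_i)$ on $\overline{B(z,\rho_i)}$.

This bound persists for a time $s_i$. Apply \eqref{eq:cauchy} with $r=\rho_i/2\ge s_i$, and then \eqref{eq:almost-monotone}. For $0<s\le s_i$ we obtain
\[u_{t+s}\le u_t(z)+D(s_i)\le u_{t+s}(z)+3D(s_i)\qquad\text{on }B(z,\rho_i/2).\]
By Lemma~\ref{lem:gradient}, the mean of $|m_{t+s}|$ over $B(z,\rho_i/4)$ is at most
\[\frac{12CD(s_i)}{\rho_i}=12C\Lambda_ie^{1-\Lambda_i}\le e^{-\Lambda_i/2}\]
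for large $i$. Hence $F(t+s,z)\ge\Lambda_i/2$ for every $0<s\le s_i$, and
\[\int_t^{t+s_i}G\ge\frac{\Lambda_is_i}2=\frac{D(s_i)}2.\]
This contradicts \eqref{eq:dominant}.
\end{proof}

\subsection{Plateau times have finite entropy}
After a plateau, the potential falls by about $s\log(1/s)$ in time $s$. The total fall is finite, which limits how often a given disk can be a plateau.

\begin{proposition}\label{prop:BC}
For every open disk $B$ and every $T<1$, the closure of $E_B\cap[0,T]$ is either empty or a Beurling--Carleson set.
\end{proposition}
\begin{proof}
Write $B=B(c,2r)$ and choose a regular point $z\in B(c,r)$. By \eqref{eq:line}, $A:=\sup_{t\le T}|u_t(z)|$ is finite. Let $t_1<\cdots<t_N$ belong to $E_B\cap[0,T]$, and put $s_i:=t_{i+1}-t_i$. Since $u_{t_i}$ is constant on $B$, \eqref{eq:cauchy} gives
\[u_{t_{i+1}}(z)\le u_{t_i}(z)+s_i\log\frac{s_i}r.\]
Summing, we obtain $\sum_is_i\log(r/s_i)\le2A$. The integral of $\log(1/\dist(t,\{t_1,\ldots,t_N\}))$ over $[t_i,t_{i+1}]$ is $s_i\log(2e/s_i)$. Each of $[0,t_1]$ and $[t_N,1]$ contributes at most one. Therefore
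\[\int_0^1\log\frac1{\dist(t,\{t_1,\ldots,t_N\})}\,dt\le2+2A+\logp\frac{2e}r.\]
Let the finite sets increase to a dense subset of $E_B\cap[0,T]$, and use monotone convergence.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The evolution equation}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Existence of limit flows was shown after Lemma~\ref{lem:limit}. Given any limit flow, pass to a further subsequence as in Lemmas~\ref{lem:limit} and~\ref{lem:defect}. Then $\mu_t=\Lap u_t$ at $t=0$ and outside a countable set, hence for all $t$ by left continuity.

Assertion (1) is contained in those two lemmas. Assertion (2) follows from Proposition~\ref{prop:BC}, applied to rational disks and rational $T$. Taking $\varphi=\Lap f$ in \eqref{eq:potential} gives \eqref{eq:main}, and $\sigma$ is carried by $\Pi$ by Proposition~\ref{prop:plateau}.

Suppose that $\sigma'$ also has the properties in (3). Choose a finite measure $\tau$ on $[0,1)$ with the same null sets as $A\mapsto(\sigma+\sigma')(A\times\C)$, and disintegrate $\sigma-\sigma'$ as $d\lambda_t(z)\,d\tau(t)$. By \eqref{eq:main}, applied to a countable dense family of test functions, $\Delta\lambda_t=0$ for $\tau$-almost every $t$. By Weyl's lemma, $\lambda_t$ has a harmonic density. Since both measures are carried by $\Pi$, this density vanishes almost everywhere on $\{m_t\ne0\}$. That set has positive area because $\mu_t\ne0$. A harmonic function vanishing on a set of positive area is zero, so $\sigma=\sigma'$.

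Finally, the difference of sums in (4) equals $\int\Lap f\,\ell_n(t,\cdot)\,d^2z$. Let $K$ be the support of $f$, and let $H\subset[0,1)\setminus S$ be compact. Vague convergence gives
\[\limsup_n\int_{H\times K}|\ell_n-\ell|\,dt\,d^2z\le\sigma(H\times K)=0.\]
By (2), the length of $H$ can be taken arbitrarily close to one. This proves convergence in measure along the further subsequence. The same argument applies to any subsequence of the one defining the flow, and (4) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transport}]
Since $t\mapsto m_t$ is left-continuous in $\Lloc$, we have $m_t=m(t,\cdot)$ almost everywhere on every time slice of $O$. Thus $O$ misses $\Pi$, and $\partial_tu=\log|m|$ in distributions on $O$.

Fix $t$, and let $m^\varepsilon$ and $\mu^\varepsilon$ be mollifications of $m_t$ and $\mu_t$ by the same kernel. Then $\bar\partial m^\varepsilon=\pi\mu^\varepsilon$, and $m^\varepsilon\to m$ locally uniformly on the slice. Wherever $m^\varepsilon\ne0$,
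\[\Lap\log|m^\varepsilon|=\frac2\pi\operatorname{Re}\partial\Bigl(\frac{\bar\partial m^\varepsilon}{m^\varepsilon}\Bigr)=\operatorname{div}\Bigl(\frac{\mu^\varepsilon}{m^\varepsilon}\Bigr).\]
Letting $\varepsilon\to0$ gives $\Lap\log|m|=-\operatorname{div}(\mu_tV)$, which proves the first assertion.

If $m$ is $C^1$, apply $2\partial$ to $\partial_tu=\log|m|$. Since $\bar\partial m$ is real,
\[\partial_tm=\frac{\partial m}m+\frac{\bar\partial m}{\bar m}=-(V\cdot\nabla)m.\]
The same equation then holds for $V=-1/m$.
\end{proof}

\begin{remark}
If $\mu_t$ has a smooth density $p$ on $\R$, then $m_t(x+i0)=\pi(Hp-ip)$, where $H$ is the Hilbert transform. Where $p>0$, equation \eqref{eq:pde} becomes Steinerberger's equation $\partial_tp+\frac1\pi\partial_x\arctan(Hp/p)=0$. If $\mu_t$ is radial and $M(t,r):=\mu_t(B(0,r))$ is smooth and positive, then $m_t(z)=M(t,|z|)/z$. In that case \eqref{eq:pde} becomes $\partial_tM=r\,\partial_rM/M-1$, the integrated form of the O'Rourke--Steinerberger equation.
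\end{remark}

\subsection{Prescribing the times of collapse}
We prescribe an exponential profile for the coefficients, as in \cite{KZ14}. Here the coefficients are deterministic and the profile is not concave.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Theorem~\ref{thm:main} shows that (2) implies (1). Conversely, let $\tau$ be carried by the union of Beurling--Carleson sets $E_1,E_2,\ldots$. By dominated convergence, choose $\delta_i>0$ so small that
\[W(s):=\sum_i\logp\frac{\delta_i}{\dist(s,E_i)}\]
is integrable on $[0,1]$. Put
\[g(t):=-\tau([0,t))-\int_0^tW,\qquad P_n(z):=\sum_{j=0}^ne^{ng(j/n)}\frac{(nz)^j}{j!}.\]
The function $g$ is bounded, nonincreasing, and left-continuous, hence upper semicontinuous.

We have $1\le\max_{|z|\le1}|P_n|\le e^n$, and the leading coefficient is at least $e^{ng(1)}$. By Jensen's formula, $\int\logp|z|\,d\mu_{n,0}\le1-g(1)$, so the zero measures are tight. Pass to a subsequence on which they converge, on which $\frac1n\log\max_{|z|\le1}|P_n|$ converges, and on which Lemmas~\ref{lem:limit} and~\ref{lem:defect} hold. We may then define $u$ using $P_n$ without normalization, since this only adds a constant to it.

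We have $v_{n,k}(0)=g(k/n)$ and
\[\frac{|P_n^{(k)}(z)|}{n^k}\le\sum_{j=0}^{n-k}e^{ng((k+j)/n)}\frac{(n|z|)^j}{j!}\le e^{n(g(k/n)+|z|)}.\]
As in Lemma~\ref{lem:TC}, it follows that $u_t(0)=g(t)$ and that, for $z\ne0$,
\begin{equation}\label{eq:example}
u_t(z)\le\sup_{0\le s\le1-t}\Bigl\{g(t+s)+s\log\frac{e|z|}s\Bigr\}\le g(t)+|z|.
\end{equation}
If $t\in E_i$ and $t<1$, then $\dist(t+x,E_i)\le x$, so
\[g(t+s)\le g(t)-\int_0^s\log\frac{\delta_i}x\,dx=g(t)-s\log\frac{e\delta_i}s.\]
By \eqref{eq:example} and Lemma~\ref{lem:facts}(3),
\begin{equation}\label{eq:flat}
u_t\equiv g(t)\quad\text{on }B_i:=B(0,\delta_i),\qquad t\in E_i\cap[0,1).
\end{equation}

First let $t$ be an atom of $\tau$. It belongs to some $E_i$. For $t'>t$, \eqref{eq:example} and \eqref{eq:flat} give $u_{t'}(z)-u_t(z)\le|z|-\tau(\{t\})$ on $B_i$. Use \eqref{eq:potential} with a nonnegative $\varphi$ supported near the origin, and let $t'\downarrow t$. This gives $\sigma(\{t\}\times\C)>0$.

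Next fix $i$ and $T<1$, and put $E:=E_i\cap[0,T]$. Let $E'$ be obtained from $E$ by deleting the countably many points that are isolated from the right. Let $\psi(t)$ be the mean of $u_t-g(t)$ over $B_i$. By \eqref{eq:potential}, $\psi(b)-\psi(a)=\nu([a,b))$ for a finite signed measure $\nu$ on $[0,T]$ of the form
\[\nu=\tau-|B_i|^{-1}\sigma(\,\cdot\times B_i)+(\text{an absolutely continuous measure}).\]
By \eqref{eq:flat}, $\nu([a,b))=0$ whenever $a,b\in E$. The set $[a,b)\setminus E'$ is a countable disjoint union of intervals of this kind, one for each gap of $E$ in $[a,b]$. Hence $\nu(E'\cap[a,b))=0$. The sets $E'\cap[a,b)$ form a $\pi$-system that contains $E'$ and generates its Borel subsets, so $\nu|_{E'}=0$. Since $E'$ is Lebesgue null,
\[\tau=|B_i|^{-1}\sigma(\,\cdot\times B_i)\qquad\text{on }E'.\]
A Borel set of positive $\tau$-measure either contains an atom or meets one of the sets $E'$ in positive $\tau$-measure. This proves (2).
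\end{proof}

\subsection{Randomness prevents collapse}
\begin{proof}[Proof of Theorem~\ref{thm:random}]
Let the zeros lie in $B(0,R)$, and fix a rational $T<1$. For $z\in\C$, put $y_j:=X_{n,j}-z$ and $A:=R+|z|$, and expand
\[P_n(z+h)=\sum_ka_kh^k,\qquad\frac{P_n(z+h)}{h-y_j}=\sum_kb_{j,k}h^k,\qquad b_{j,-1}:=0.\]
Then $a_k=b_{j,k-1}-y_jb_{j,k}$. The product rule gives $\sum_jb_{j,k-1}=ka_k$, and hence
\[(n-k)a_k=-\sum_jy_jb_{j,k}.\]
Put $\beta_k:=\max_j|b_{j,k}|$ and $L(z):=2A/(1-T)$. For $k\le Tn$, these identities give
\[|a_k|\le\frac A{1-T}\beta_k,\qquad\beta_{k-1}\le|a_k|+A\beta_k\le L(z)\beta_k.\]
Therefore
\begin{equation}\label{eq:backward}
|a_k|\le L(z)^{l-k+1}\beta_l,\qquad0\le k\le l\le Tn.
\end{equation}

If $|a_l|<e^{-\varepsilon n}|b_{j,l}|$, then $y_j$ is within $e^{-\varepsilon n}$ of $b_{j,l-1}/b_{j,l}$. This ratio depends only on $z$ and on the other zeros. Fix $z$ and $q\in(0,T]$, and take $l=\lfloor qn\rfloor$. By \eqref{eq:noise} and the Borel--Cantelli lemma, almost surely, for every $\varepsilon>0$,
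\begin{equation}\label{eq:nocancel}
\beta_l\le e^{\varepsilon n}|a_l|\qquad\text{for all large }n.
\end{equation}
By Fubini's theorem, almost surely this holds for almost every pair $(q,z)$. Fix such an outcome on which also $\mu_{n,0}\weak\mu$. Take any limit flow, and construct its potential $u$ as in Section~\ref{sec:prelim}.

We have $v_{n,k}(z)=\frac1n\log|a_k|+\frac1n\log(k!/n^k)$. When $k/n\to t$, the last term tends to $\chi(t):=t\log(t/e)$. Combine \eqref{eq:backward} and \eqref{eq:nocancel} with Lemma~\ref{lem:limit}, passing to almost everywhere convergent subsequences. We obtain
\[u_p(z)-\chi(p)\le u_q(z)-\chi(q)+(q-p)\log L(z)\qquad\text{for almost every }z.\]
This holds for almost every $q\le T$ and every $p<q$ that is zero or a continuity time. By left continuity in $\Lloc$, it extends to all $0\le p<q\le T$. Using it at rational times, together with \eqref{eq:line}, we find that for almost every $z$ the function
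\[t\mapsto u_t(z)-\chi(t)+t\log L(z)\]
is nondecreasing on $[0,T]$. By \eqref{eq:line} again, $\sigma_z$ is bounded above on $[0,T)$ by an absolutely continuous measure. It is singular by Proposition~\ref{prop:singular}, so it vanishes there. Letting $T\uparrow1$ through the rationals gives $\sigma=0$. Weak continuity follows from \eqref{eq:main} and $\mu_t(\C)=1-t$.
\end{proof}

\begin{remark}
The exponential scale in \eqref{eq:noise} is the correct one. Move each zero of $z^n-1$ by at most $e^{-\varepsilon n}$, with $\varepsilon>0$ fixed. The resulting monic polynomial equals $(z^n-1)(1+O(ne^{-\varepsilon n}))$ on $B(0,1/2)$. Its derivative is therefore exponentially small on $B(0,1/4)$, while the polynomial itself is close to $-1$. By Lemma~\ref{lem:limit}(3), $u_t$ is discontinuous at $t=0$, so every limit flow still has $\sigma(\{0\}\times\C)>0$.
\end{remark}

\end{document}
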